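\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}

\title[Homogenization to all orders without convexity]{Dirichlet eigenvalues and boundary layers to all orders in periodic homogenization without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study elliptic systems with $\eps$-periodic coefficients in a smooth bounded domain, which need not be convex and may have degenerate contacts with the lattice hyperplanes. We prove that the Dirichlet eigenvalues, and the solutions of the oscillating Dirichlet problem away from the boundary, have asymptotic expansions to every order. Each term is the product of a rational power of $\eps$, a power of $\log\eps$ and an almost periodic function of $1/\eps$. This holds for almost every rotation of any smooth domain, and for every smooth algebraic domain whose coefficients are algebraic numbers or satisfy a Diophantine condition. An arithmetic assumption cannot be avoided: for a quartic oval, the solutions have such expansions if and only if the slope of its axes is not a Liouville number. The proof combines a parametrix of arbitrary accuracy, valid on every smooth boundary, with resolution of singularities in families.
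\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the behaviour, to all orders in $\eps$, of the solution $u^\eps=u^\eps(x)\in\R^N$ of
\begin{equation}\label{sys}
\left\{\begin{array}{rll}
L_\eps u^\eps:=-\nabla\cdot A\left(\frac x\eps\right)\nabla u^\eps&=f(x),&x\in\Omega,\\
u^\eps&=g\left(x,\frac x\eps\right),&x\in\Sigma:=\partial\Omega,
\end{array}\right.
\end{equation}
and of the Dirichlet eigenvalues of $L_\eps$. Here $N\geq1$, $d\geq2$, and $\Omega\subset\R^d$ is a bounded domain with $C^\infty$ boundary and unit normal $n=n(x)$. On the tensor $A=A^{\alpha\beta}(y)\in M_N(\R)$ we assume
\begin{description}
\item[(A1) ellipticity] $A(y)v\cdot v\geq c_0|v|^2$ for some $c_0>0$ and all $y\in\R^d$, $v\in\R^{N\times d}$;
\item[(A2) periodicity] $A$ is a function on $\T^d:=(\R/2\pi\Z)^d$;
\item[(A3) regularity] $A\in C^\infty(\T^d)$.
\end{description}
The data are $f\in C^\infty(\overline\Omega)$ and $g\in C^\infty(\Sigma\times\T^d)$. Using the period $1$ instead of $2\pi$ only rescales $\eps$. The homogenized operator is denoted by $L_0$.

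\subsection{Two-scale expansions in a bounded domain}

Without a boundary, the ansatz $\sum_j\eps^ju^j(x,x/\eps)$ can be pushed to any order \cite{BLP}. In a bounded domain it violates the Dirichlet condition at order $\eps$, even when $g=0$. The defect is compensated by a boundary layer corrector, which solves \eqref{sys} with oscillating data. This corrector leaves a tail inside $\Omega$. Hence no term after the first, either of $u^\eps$ or of an eigenvalue, can be found without understanding it.

The difficulty is that $\Sigma$ cuts the lattice in every direction. For $\xi\in\R^d$ and $x\in\Sigma$ let
\[
\xi'(x):=\xi-(\xi\cdot n(x))\,n(x)
\]
be the tangential part of $\xi$. The mode $e^{i\xi\cdot x/\eps}$, $\xi\in\Z^d\setminus\{0\}$, stops oscillating along $\Sigma$ at the \emph{resonant points}, where $\xi'(x)=0$. As $\xi$ varies, these points fill densely the curved part of the boundary. If the curvature is allowed to vanish, the resonant sets can be degenerate and non isolated.

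\subsection{Previous results on boundary layers}

Flat boundaries with rational normals are treated in \cite{SV,MV,AA}. G\'erard-Varet and Masmoudi \cite{GM1} dealt with normals satisfying a small divisors condition. Prange \cite{P1} proved that the half-space boundary layer has a tail for every irrational normal, and that it can approach this tail very slowly when the small divisors condition fails. The behaviour of the tail near rational normals is studied in \cite{FZ,SZ2}, and a cell problem for it is given in \cite{Mo}.

For curved boundaries, the limit of \eqref{sys} was identified in \cite{GM2} when $\Omega$ is uniformly convex. Nearly optimal $L^2$ rates were obtained in \cite{AKMP,SZ1}, after the constant coefficient analysis of \cite{ASS}. Domains of finite type are covered by \cite{Z1}.

These results determine the first correction to an eigenvalue. In a uniformly convex domain, a simple eigenvalue satisfies $\lambda^\eps=\lambda^0+\eps\lambda^1+O(\eps^r)$ for all $r<5/4$ if $d=2$, and all $r<3/2$ if $d\geq3$ \cite{P2,Z2}. The known exponent is smaller in domains of finite type. Armstrong and Venkatraman \cite{AV} reach all orders in the whole space with a confining potential, a setting chosen to avoid boundary layers. They point out that the higher order terms in a bounded domain are out of reach of the existing theory.

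\subsection{Outline of the results and of the method}

\begin{defi}\label{defexp}
A family $v^\eps$ of functions on a compact set $E$ has a \emph{complete expansion} if for every $M$ there is a finite set $\mathcal E_M\subset\Q\times\mathbb N$ such that, uniformly on $E$,
\begin{equation}\label{exp}
v^\eps(x)=\sum_{(r,l)\in\mathcal E_M}\eps^r|\log\eps|^l\sum_{\nu}e^{i\nu/\eps}\,v_{r,l,\nu}\Bigl(x,\frac x\eps\Bigr)+O(\eps^M).
\end{equation}
Here $\nu$ runs over a countable subset of $\R$, and $\sum_\nu\|v_{r,l,\nu}\|_{C^j(E\times\T^d)}<\infty$ for all $j$. The same definition, without $x$, applies to numbers and matrices.
\end{defi}

We omit from \eqref{exp} the terms which are themselves $O(\eps^M)$. The others are unique (section \ref{secuniq}).

Call a tuple $\alpha\in\R^s$ \emph{Diophantine} if for each degree there is $\tau$ such that $|P(\alpha)|\geq(1+H)^{-\tau}$ whenever $P$ is an integer polynomial of that degree, with coefficients bounded by $H$, and $P(\alpha)\neq0$. Tuples of algebraic numbers are Diophantine by Liouville's inequality, and so is almost every tuple. We work in either of two settings:
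\begin{description}
\item[(ALG)] there is a polynomial $P_\Omega$, whose coefficients form a Diophantine tuple, such that $P_\Omega=0$ and $\nabla P_\Omega\neq0$ on $\Sigma$;
\item[(DIV)] there are $c,\tau>0$ such that $|\xi'(x)|+|\det dn(x)|\geq c|\xi|^{-\tau}$ for all $x\in\Sigma$ and $\xi\in\Z^d\setminus\{0\}$.
\end{description}
Condition {\bf(ALG)} puts no restriction on the curvature. It allows contacts of any finite order with lattice hyperplanes, and resonant curves such as the top circle of a torus. Condition {\bf(DIV)} is a small divisors assumption for curved boundaries, and it is generic.

\begin{prop}\label{propae}
For every smooth bounded domain $\Omega$, almost every rotation of $\Omega$ satisfies {\bf(DIV)}.
\end{prop}

Our main results are the next two theorems.

\begin{theo}\label{theoeig}
Assume {\bf(ALG)} or {\bf(DIV)}, and let $A$ be symmetric. Let $\lambda^0$ be a Dirichlet eigenvalue of $L_0$ of multiplicity $q$. For small $\eps$, the $q$ Dirichlet eigenvalues of $L_\eps$ which tend to $\lambda^0$ are the eigenvalues of a symmetric $q\times q$ matrix $H^\eps$, and $H^\eps-\lambda^0I$ has a complete expansion with exponents $r\geq1$.

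In particular, if $\lambda^0$ is simple, the eigenvalue $\lambda^\eps$ has a complete expansion. So has the normalized eigenfunction, with a suitable sign, on every compact subset of $\Omega$.
\end{theo}

\begin{theo}\label{theosol}
Assume {\bf(ALG)} or {\bf(DIV)}. The solution of \eqref{sys} has a complete expansion, with exponents $r\geq0$, on every compact subset of $\Omega$.
\end{theo}

Fractional powers and oscillations are unavoidable in Theorem \ref{theosol}. For the Laplacian in $\{x_1^{2m}+x_2^{2m}<1\}$, with $f=0$ and $g=\cos y_1$, stationary phase shows that the leading term of $u^\eps(0)$ is $c\,\eps^{1/2m}\cos(1/\eps-\pi/4m)$, with $c>0$. An arithmetic assumption is unavoidable too, as in the half-space \cite{P1}.

\begin{theo}\label{theoliou}
Let $\theta\in\R$ and $\Omega_\theta:=\{(x_1+\theta x_2)^4+(x_2-\theta x_1)^4<1\}\subset\R^2$. The conclusion of Theorem \ref{theosol} holds in $\Omega_\theta$ for all $A,f,g$ if and only if $\theta$ is not a Liouville number.
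\end{theo}

We do not compute the exponents, and we do not decide which logarithms actually occur.

The proof has four steps.
\begin{enumerate}
\item We keep the Fourier modes $|\xi|\leq R$ of the microstructure. This gives a large system with \emph{constant} coefficients, which a single layer potential reduces to the boundary.
\item We invert the boundary operator by an iteration. Each step solves a half-space problem algebraically, then solves homogenized problems on the curved boundary, and gains a fixed power of $\eps$. This works on \emph{every} smooth domain, with no arithmetic assumption (Theorem \ref{theopar}). It expresses the solution, up to $O(\eps^M)$, by oscillatory integrals over a number of boundary points which is independent of $R$.
\item We expand these integrals by resolving singularities in families. The assumptions {\bf(ALG)} and {\bf(DIV)} enter only here. They keep all constants polynomial in $R$.
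\item Holomorphic dependence on $A$ shows that the coefficients converge faster than any power of $R$, which removes the truncation.
\end{enumerate}
The first step is a Galerkin form of the lifting used in \cite{GM1,GM2}; Fourier truncations also appear in \cite{Mo}. Trading polynomial losses in a cutoff against rapid convergence is inspired by \cite{PS}. The use of resolution of singularities for oscillatory integrals is classical \cite{AGV}, and Lemma \ref{lempush} is a form of the singular asymptotics lemma of \cite{BS}.

\subsection{Organization of the paper}

Section \ref{secred} contains the reduction to the boundary. Section \ref{secamp} introduces a class of amplitudes, in which the boundary equation is solved in section \ref{secinv}. The oscillatory integrals are expanded in section \ref{secasy}. Theorems \ref{theoeig} and \ref{theosol} are proved in section \ref{secproof}, and Proposition \ref{propae} and Theorem \ref{theoliou} in section \ref{secari}.

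\subsection{Notations}

We put $h:=\sqrt\eps$ and assume $h\leq h_0$, a small constant. We write $D=-i\nabla$ and
\[
e_\xi(x):=e^{i\xi\cdot x/\eps},\qquad \varrho_\xi(x):=\bigl(|\xi'(x)|^2+h^2\bigr)^{1/2}.
\]
The cutoff $\chi\in C^\infty([0,\infty))$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For small $v\in T_x\Sigma$, $\Gamma_x(v)$ is the point of $\Sigma$ near $x$ which projects onto $x+v$.

For a vector $X$, the point $[X]:=(X,1)/\sqrt{1+|X|^2}$ lies in a closed half sphere. We use two elementary facts.
\begin{description}
\item[(C1)] Schwartz functions of $X$ are smooth functions of $[X]$, and linear vector fields in $X$ are smooth vector fields in $[X]$.
\item[(C2)] If $X=LX'$ and $X'=L'X$, where the matrices $L,L'$ depend smoothly on other variables, then $[X]$ is a smooth function of these variables and of $[X']$.
\end{description}
For (C2), write $[X']=(\vartheta',\vartheta_0)$ and normalize $(L\vartheta',\vartheta_0)$, whose length is bounded below at the points considered.

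\section{Reduction to an equation on the boundary}\label{secred}

In sections \ref{secred} to \ref{secinv}, $\Omega$ is an arbitrary smooth bounded domain.

\subsection{An auxiliary problem and its truncation}

Fix $c_1,C_1>0$ and a compact set $\mathcal C\subset\mathbb C$. A smooth periodic complex tensor $A$ is \emph{admissible} if $|A|\leq C_1$ and $\Rea Av\cdot\bar v\geq c_1|v|^2$. Choose $\kappa\in C_c^\infty(\R^d)$ so that, for all $\lambda\in\mathcal C$, the function $\mu:=\kappa-\lambda$ satisfies
\[
\tfrac{c_1}2|k|^2+\Rea\mu(k)\geq1,\qquad k\in\R^d.
\]
For $F$ in the Schwartz class, the Lax--Milgram lemma gives a unique solution $u=\mathcal T_\eps(F,g)\in H^1(\R^d)$ of
\begin{equation}\label{aux}
L_\eps u+\mu(D)u=F\quad\text{in }\R^d\setminus\Sigma,\qquad u=g(x,x/\eps)\quad\text{on }\Sigma.
\end{equation}
The smoothing term $\kappa(D)$ will be removed in section \ref{secback}.

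Let $\Lambda:=\{\xi\in\Z^d:|\xi|\leq R\}$, where $R\geq2$. Let $\hat A(\xi)$ and $g_\xi(x)$ be the Fourier coefficients in $y$. The truncated problem is, for $\xi\in\Lambda$,
\begin{equation}\label{trunc}
-\sum_{\eta\in\Lambda}\nabla\cdot\hat A(\xi-\eta)e_{\xi-\eta}\nabla u_\eta+\mu(D)u_\xi=\delta_{\xi0}F\quad\text{in }\R^d\setminus\Sigma,\qquad u_\xi=e_\xi g_\xi\quad\text{on }\Sigma.
\end{equation}
The matrix $(\hat A(\xi-\eta)e_{\xi-\eta}(x))$ is a compression of the multiplication by $A(x/\eps+\cdot)$ on $L^2(\T^d)$. Hence \eqref{trunc} is coercive, uniformly in $R$. We put $u[R,A,g]:=\sum_\xi u_\xi$.

A quantity is \emph{moderate} if it is bounded by $CR^{C'}$, uniformly in $h$, in admissible $A$, in $\lambda\in\mathcal C$, and in $(F,g)$ in a bounded set. The constants may depend on the orders of differentiation and approximation. Only $C$ may depend on the bounded set. We write $a\lesssim b$ if $a/b$ is moderate. \emph{Until the end of section \ref{secasy}, ``smooth'' includes the requirement that each $C^j$ norm be moderate.}

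The vector $U:=(e_{-\xi}u_\xi)_\xi$ solves a system with constant coefficients:
\[
\eps^{-2}(\mathsf A+\mathsf M)(\eps D)\,U=(\delta_{\xi0}F)_\xi\quad\text{in }\R^d\setminus\Sigma,\qquad U=(g_\xi)_\xi\quad\text{on }\Sigma,
\]
where
\[
\mathsf A(\omega)_{\xi\eta}:=(\omega+\xi)_\alpha\hat A^{\alpha\beta}(\xi-\eta)(\omega+\eta)_\beta,\qquad
\mathsf M(\omega):=\diag\,\eps^2\mu\bigl((\omega+\xi)/\eps\bigr).
\]
We call $\mathsf M$ the mass. We shall also use the artificial mass $\mathsf M=h^2I$. Set $\mathfrak m=\eps$ for the true mass and $\mathfrak m=h$ for the artificial one. In both cases
\begin{equation}\label{coer}
\Rea(\mathsf A+\mathsf M)\geq\diag\bigl(\tfrac{c_1}2|\omega+\xi|^2+\mathfrak m^2\bigr).
\end{equation}

\subsection{The symbol near its singular points}

Let $\Pi_\xi$ be the projection on the component $\xi$. At $\omega=-\xi+w$, with $|w|\leq1/2$, separate this component from the others:
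\[
\mathsf A+\mathsf M=\begin{pmatrix}w\cdot\hat A(0)w+\mathsf M_\xi&w\cdot\mathsf b\\ \mathsf c\cdot w&\mathsf d\end{pmatrix}.
\]
Here $\mathsf b$, $\mathsf c$, $\mathsf d$ and $\mathsf d^{-1}$ are smooth in $(w,\mathfrak m)$. The Schur complement of $\mathsf d$ is
\begin{equation}\label{schur}
\mathfrak s=A^0_\xi(w)+\mathsf M_\xi+w\cdot\mathsf E(w,\mathfrak m)w,\qquad\mathsf E(0,0)=0,
\end{equation}
where $\mathsf E$ is smooth and $A^0_\xi$ is a matrix valued quadratic form. By \eqref{coer}, $\Rea\mathfrak s\geq\frac{c_1}2|w|^2+\mathfrak m^2$.

The form $A^0_\xi$ is the homogenized symbol obtained by solving the cell problem with the modes $\Lambda-\xi$. The energy estimate for that problem gives $\Rea A^0_\xi(w)\geq c_1|w|^2$ and $|A^0_\xi(w)|\leq C|w|^2$, with $C$ independent of $R$. Put
\[
\mathsf A^0(\omega):=\diag A^0_\xi(\omega+\xi),\qquad\mathsf K:=(\mathsf A+\mathsf M)^{-1}-(\mathsf A^0+\mathsf M)^{-1}.
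\]
In the block inversion formula the terms of order $-2$ cancel. Therefore
\begin{equation}\label{Kdec}
\begin{gathered}
\mathsf K(-\xi+w)=\Pi_\xi\mathsf k_1+\mathsf k_2\Pi_\xi+\mathsf k_3,\\
|\nabla^j\mathsf k_1|+|\nabla^j\mathsf k_2|\lesssim(|w|+\mathfrak m)^{-1-j},\qquad|\nabla^j\mathsf k_3|\lesssim(|w|+\mathfrak m)^{-j}.
\end{gathered}
\end{equation}
Away from $-\Lambda$, $\mathsf K$ is a classical symbol of order $-2$, smooth in $\mathfrak m$.

\subsection{The single layer operator}

With the true mass, let $\cG:=\eps^2(\mathsf A+\mathsf M)^{-1}(\eps D)$. We look for
\begin{equation}\label{ansatz}
U=U_F+\eps^{-1}\cG(\sigma\delta_\Sigma),\qquad U_F:=\cG(\delta_{\xi0}F)_\xi.
\end{equation}
The function $U_F$ is smooth in $(x,\eps)$, with bounded Sobolev norms. Indeed, for $|\eps k|\leq1/2$ the symbol of $\cG$ at the frequency $k$ is smooth in $\eps$ by \eqref{schur}, with derivatives growing polynomially in $k$. Elsewhere the decay of $\hat F$ absorbs all negative powers of $\eps$.

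The equation for $\sigma$ is
\[
S\sigma=(g_\xi)_\xi-U_F|_\Sigma,\qquad S\sigma:=\eps^{-1}\cG(\sigma\delta_\Sigma)|_\Sigma.
\]
We write $S=S^0+W$, where $S^0:=\eps^{-1}\diag(e_{-\xi}S_\xi e_\xi)$ and $S_\xi$ is the single layer operator of $A^0_\xi(D)+\mu(D)$. The kernel of $W$ is $\eps^{1-d}\check{\mathsf K}((x-y)/\eps)$.

The operator $S_\xi$ does not depend on $\eps$. It is a classical pseudodifferential operator of order $-1$ on $\Sigma$, with principal symbol $\frac1{2\pi}\int_\R A^0_\xi(k'+tn)^{-1}dt$; see \cite[\S18.2]{Ho}. Since $\Rea\langle S_\xi\sigma,\sigma\rangle\geq c\|\sigma\|^2_{H^{-1/2}}$, it has an inverse, which is classical of order $1$. All the bounds are uniform, because $A^0_\xi$ and $\lambda$ range over compact sets. We put $\cP:=(S^0)^{-1}$.

Let $\phi_\xi(\omega):=\chi(4|\omega+\xi|)$ for $\xi\in\Lambda\setminus\{0\}$, and $\phi_0:=1-\sum_{\xi\neq0}\phi_\xi$. Cutting the symbols with this partition of unity, we write
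\begin{equation}\label{split}
\cG=\sum_\xi e_{-\xi}\cG_\xi e_\xi,\qquad W=\sum_\xi e_{-\xi}W_\xi e_\xi,\qquad\cP=\sum_\xi e_{-\xi}\bigl(\eps S_\xi^{-1}\Pi_\xi\bigr)e_\xi.
\end{equation}
A kernel is \emph{standard} if it has the form
\begin{equation}\label{standard}
h^{-b}\Bigl(\beta_0(x,y,h)+\int_0^1t^{1-d}\beta\Bigl(x,y,\frac{x-y}t,t,h,[\eps/t]\Bigr)dt\Bigr),
\end{equation}
where $b$ is a fixed integer, $\beta_0$ and $\beta$ are smooth, and $\beta$ is a Schwartz function of its third argument.

\begin{lem}\label{lemstd}
The kernels of $\cG_\xi$, $W_\xi$ and $S_\xi^{-1}(1-\Delta_\Sigma)^{-1}$ are standard.
\end{lem}

\begin{proof}
Write $1=\chi(|k|)+\int_0^1\psi(t|k|)\,dt/t$, where $\psi(s)=-s\chi'(s)$. The symbol of $\cG_\xi$ is $\eps^2\phi_\xi(\mathsf A+\mathsf M)^{-1}$, evaluated at $-\xi+\eps k$. For bounded $k$ it is smooth in $(k,\eps)$, because $\mathfrak s/\eps^2$ is smooth with real part at least $1$. This gives $\beta_0$.

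Now let $k=\upsilon/t$ with $1\leq|\upsilon|\leq2$, and put $s=\eps/t$. For $s\leq1/4$,
\[
\mathfrak s/s^2=A^0_\xi(\upsilon)+t^2\mu(\upsilon/t)+\upsilon\cdot\mathsf E(s\upsilon,st)\upsilon
\]
is smooth in $(\upsilon,s,t)$, with real part at least $c_1/2$. For $s\geq1/8$ the symbol is classical of order $-2$. So in all cases it equals $t^2$ times a smooth function of $(\upsilon,t,h,[s])$. Fourier inversion in $\upsilon$ gives $\beta$. The same argument applies with $\mathsf A^0$, hence to $W_\xi$.

In graph coordinates $z$, a classical symbol of order $-1$, evaluated at $\upsilon/t$, is $t$ times a smooth function of $(z,\upsilon,t)$. This gives \eqref{standard} with a Schwartz function of $(z-\tilde z)/t$, where $z,\tilde z$ are the coordinates of $x,y$. The vector $x-y$ lies in a hyperplane depending smoothly on $(x,y)$, and we extend $\beta$ off this hyperplane by a cutoff.
\end{proof}

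\section{Amplitudes on the boundary}\label{secamp}

\subsection{Tame integrals}

\begin{defi}
A \emph{tame integral} is a function of $x_0\in\Sigma$ and $h$ of the form
\begin{equation}\label{tame}
h^{-b}\int_{\Sigma^J\times[0,1]^{J'}}G\bigl(x_0,\dots,x_J,t,h,[\ell_1X_1],\dots,[\ell_qX_q]\bigr)\prod_{j=1}^Je_{\zeta_j}(x_j)\,dx_1\cdots dx_J\,dt,
\end{equation}
where
\begin{itemize}
\item $G$ is smooth;
\item each $\ell_i$ is a Laurent monomial in $t_1,\dots,t_{J'},h$;
\item each $X_i$ is $(\zeta'(x_j),h)$ or $(x_j-x_{j'},h)$, for some $0\leq j,j'\leq J$;
\item all the vectors $\zeta,\zeta_j$ belong to $\Z^d$ and have length at most $2R$.
\end{itemize}
Its \emph{complexity} is the maximum of $b,J,J',q$ and the absolute values of the exponents in the $\ell_i$. An \emph{amplitude} is a sum of a moderate number of tame integrals, whose complexity is bounded independently of $R$.
\end{defi}

The choice $\zeta=0$ provides the variables $[\ell]$, for any Laurent monomial $\ell$. Applied to $X_i$, the operator $h\nabla_{x_j}$ gives a linear function of $X_i$ with smooth coefficients. By (C1),
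\begin{equation}\label{hsmooth}
h\nabla_{x_j}\text{ preserves the form of the integrand in \eqref{tame}.}
\end{equation}
In particular an amplitude satisfies $|(h\nabla)^ja|\lesssim h^{-b}$, with $b$ independent of $j$.

We write $a=\cO(h^s)$ if $\sup|a|\lesssim h^{s-\iota}$ for every $\iota>0$. By interpolation with the preceding bound, an amplitude which is $\cO(h^s)$ also satisfies $(h\nabla)^ja=\cO(h^s)$ for all $j$.

For an operator $B$ on $\Sigma$, let $B^{\rm near}$ and $B^{\rm far}$ be obtained by multiplying its kernel by $\chi(|x-y|/h)$ and by $1-\chi(|x-y|/h)$.

\begin{lem}\label{lemstab}
Let $B$ be $W_\xi$ or $S_\xi^{-1}$, and let $|\zeta|\leq2R$. If $a$ is an amplitude, so are $e_{-\zeta}B^{\rm near}(e_\zeta a)$ and $B^{\rm far}(e_\zeta a)$.
\end{lem}

\begin{proof}
By Lemma \ref{lemstd}, the kernel of $B$ is a standard kernel, or is obtained from one by applying $1-\Delta_\Sigma$ in $y$.

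\emph{The far part.} Apart from smooth terms, its kernel is an integral in $t$ of terms
\[
(1-\chi(|x-y|/h))\,t^{-m}\beta\bigl(\dots,(x-y)/t,\dots\bigr).
\]
Put $X=(x-y,h)$. On the support $h\leq|x-y|$, so $(h/t)^m\beta$ decays rapidly in $X/t$. The term is thus $h^{-m}$ times a smooth function of $[X/t]$, $[X/h]$ and the other arguments of $\beta$. We obtain \eqref{tame} with the additional variables $y$ and $t$.

\emph{The near part.} Move $1-\Delta_\Sigma$ onto $\chi e_\zeta a$. Up to a power of $h$, we get integrals of a standard kernel against $e^{i\zeta\cdot(y-x)/\eps}\tilde a(y)$, where $\tilde a$ is an amplitude, with a smooth cutoff in $(x-y)/h$. Split the integral in \eqref{standard} by means of $\chi(t/h)$.
\begin{itemize}
\item Where $t\leq2h$, put $t=2hs$ and $y=\Gamma_x(hsv)$. The Jacobian cancels $t^{1-d}$, the factor $\beta$ is a Schwartz function of $v$, and $sv$ is bounded.
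\item Where $t\geq h$, and for $\beta_0$, put $s=1$ and $y=\Gamma_x(hv)$. Then $v$ is bounded, and the kernel is a power of $h$ times a smooth function of $x,v,t,h,[h/t],[\eps/t]$.
\end{itemize}
In both cases $y-x$ is $h$ times a smooth function of $(x,sv,h)$. So replacing $y$ by $x$ in one of the $X_i$ of $\tilde a$ amounts to applying a smooth unipotent matrix. By (C2), the integrand of $\tilde a(y)$ is a smooth function of $sv$ and of the variables in the integrand of $\tilde a(x)$. Moreover
\[
\zeta\cdot(y-x)/\eps=(s/h)\,\zeta'(x)\cdot v+\text{a smooth function of }(x,sv,h).
\]
Integration in $v$ therefore gives a Schwartz function of $(s/h)\zeta'(x)$, smooth in all the other variables. As $s\leq1$, it is a smooth function of $[(s/h)(\zeta'(x),h)]$.
\end{proof}

\subsection{The half-space symbols}

Two non parallel integer vectors have $|\zeta\wedge\tilde\zeta|\geq1$. Hence there is $c>0$ such that, on a ball of $\Sigma$ of radius $cR^{-2}$, the vectors $|\zeta|\leq2R$ for which $|\zeta'|$ takes a value below $c/R$ are all parallel.

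Call \emph{local amplitude} a function which, on each such ball, is a smooth function of $x$, $h$ and $[\zeta'(x)/h]=(\zeta',h)/\varrho_\zeta$ for a single $\zeta$. By the preceding remark and (C2), local amplitudes form an algebra, which contains all the $\varrho_\zeta$, $\zeta'/\varrho_\zeta$ and $h/\varrho_\zeta$. This algebra is stable under the inversion of matrices whose inverse is moderate. Multiplication by a local amplitude preserves amplitudes, and the bound $\cO(h^s)$.

For $\xi\in\Lambda$ and $x\in\Sigma$ define
\[
\mathsf s_\xi:=\frac1{2\pi}\int_\R\bigl(\mathsf A(-\xi+tn(x))+h^2\bigr)^{-1}dt,
\]
and define $\mathsf s^0_\xi$ in the same way with $\mathsf A^0$. Put
\[
\mathsf w_\xi:=\mathsf s_\xi-\mathsf s^0_\xi,\qquad\mathsf p_\xi:=(\mathsf s^0_\xi)^{-1},\qquad\mathsf q_\xi:=\mathsf s_\xi^{-1}.
\]
The integrands have nonnegative real part, and for $3R\leq t\leq4R$ it is at least $cR^{-2}$. So the inverses exist and are moderate. They satisfy
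\begin{equation}\label{ident}
\mathsf q_\xi=\mathsf p_\xi(I-\mathsf w_\xi\mathsf q_\xi).
\end{equation}

\begin{lem}\label{lemsym}
The matrices $\mathsf w_\xi$, $\mathsf p_\xi$, $\mathsf q_\xi$ are local amplitudes. For $\eta\in\Lambda$ and $\zeta=\eta-\xi$, both $\Pi_\eta\mathsf p_\xi=\mathsf p_\xi\Pi_\eta$ and $\Pi_\eta\mathsf q_\xi$ are $\varrho_\zeta$ times local amplitudes. The block $\eta$ of $\mathsf p_\xi$ differs by $\cO(h)$ from the principal symbol of $S_\eta^{-1}$ at $\zeta'(x)$.
\end{lem}

\begin{proof}
The block $\eta$ of $\mathsf p_\xi$ is the inverse of $\frac1{2\pi}\int(A^0_\eta(\zeta'+tn)+h^2)^{-1}dt$. It is homogeneous of degree one in $(\zeta',h)$ and smooth away from the origin, hence Lipschitz. This proves the assertions on $\mathsf p_\xi$.

Next, $\mathsf w_\xi$ is the integral along a line of $\mathsf K/2\pi$, with the artificial mass. Only the passages near the points $-\eta$ need attention. There the integrand is $\mathsf K(-\eta+\zeta'+tn)$, $|t|\leq\delta$, a rational function of $t$. We take $\delta=R^{-C}$ and may assume $\varrho:=\varrho_\zeta\ll\delta$. For complex $t$ with $C\varrho\leq|t|\leq\delta$, the matrices $\mathfrak s$ and $A^0_\eta+h^2$ are small perturbations of $t^2A^0_\eta(n)$, so the integrand has no pole.

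By Cauchy's theorem, the integral is therefore the sum of two terms. The first is an integral over the upper half circle $|t|=\delta$, which is smooth in $(x,h)$. The second is an integral around the upper half disc of radius $C\varrho$. In it we put $t=\varrho t'$. Then $\mathfrak s/\varrho^2$ is smooth and invertible, and the terms of order $\varrho^{-2}$ cancel in $\mathsf K$. So $\varrho\mathsf K$ is a smooth function of $(n,\varrho,\zeta'/\varrho,h/\varrho,t')$, and $\mathsf w_\xi$ is a local amplitude.

Finally, $I+\mathsf p_\xi\mathsf w_\xi$ has the moderate inverse $I-\mathsf q_\xi\mathsf w_\xi$. Hence $\mathsf q_\xi=(I+\mathsf p_\xi\mathsf w_\xi)^{-1}\mathsf p_\xi$ is a local amplitude. The assertion on $\Pi_\eta\mathsf q_\xi$ follows from \eqref{ident}.
\end{proof}

\section{A parametrix on an arbitrary smooth boundary}\label{secinv}

A \emph{state} is a family $\mathbf a=(a^\xi)_{\xi\in\Lambda}$ of amplitudes with values in $(\mathbb C^N)^\Lambda$. It represents the function $\langle\mathbf a\rangle:=\sum_\xi e_{-\xi}a^\xi$. Let $\mathcal B=\sum_\eta e_{-\eta}B_\eta e_\eta$ be $W$ or $\cP$, written as in \eqref{split}. It acts on states by
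\begin{equation}\label{action}
(\mathcal B\mathbf a)^\xi:=\sum_\eta e_{\xi-\eta}B^{\rm near}_\eta\bigl(e_{\eta-\xi}a^\xi\bigr)+\sum_\eta B^{\rm far}_\xi\bigl(e_{\xi-\eta}a^\eta\bigr).
\end{equation}
By Lemma \ref{lemstab} this is a state, and $\langle\mathcal B\mathbf a\rangle=\mathcal B\langle\mathbf a\rangle$. We also put $(\mathsf p\mathbf a)^\xi:=\mathsf p_\xi a^\xi$, and likewise for $\mathsf w$ and $\mathsf q$.

\subsection{The main estimate}

\begin{lem}\label{lemgain}
There is $\gamma=\gamma(d)>0$ such that, if $\mathbf a=\cO(h^s)$, then
\[
W\mathbf a=\cO(h^s),\qquad(\cP-\mathsf p)\mathbf a=\cO(h^{s+\gamma}),\qquad\mathsf p(W-\mathsf w)\mathsf q\mathbf a=\cO(h^{s+\gamma}).
\]
\end{lem}

\begin{proof}
We may take $s=0$. Let $h\leq\vartheta\leq1/8$ and $\ell:=\eps/\vartheta\leq h$. Throughout, $\zeta=\eta-\xi$, and $C$ depends only on $d$.

\emph{Step 1: kernel bounds.} Write $\mathsf K=\mathsf K^{\rm in}+\sum_\eta\chi(|\omega+\eta|/\vartheta)\mathsf K$. By \eqref{Kdec}, this gives
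\[
W_\eta=W^{\rm in}_\eta+\Pi_\eta W^1_\eta+W^2_\eta\Pi_\eta+W^3_\eta.
\]
A dyadic decomposition in frequency yields, for $j=0,1$,
\begin{equation}\label{outer}
|\nabla^jW^1_\eta|+|\nabla^jW^2_\eta|\lesssim(|x-y|+\ell)^{1-d-j},\qquad|W^3_\eta|\lesssim\eps(|x-y|+\ell)^{-d}.
\end{equation}
The kernel of $W^{\rm in}_\eta$ is $\eps^{1-d}k_\eta((x-y)/\eps)$, where
\begin{equation}\label{inner}
|Y|^j|\nabla^jk_\eta(Y)|\lesssim\vartheta^{-C}|Y|^{3/2-d}(1+|Y|)^{-4},\qquad j=0,1.
\end{equation}
With $\vartheta=1/8$ we get $\int_\Sigma|W_\eta(x,y)|\,dy\lesssim|\log h|$, which proves the first assertion. From now on $\vartheta=h^\gamma$, with $\gamma$ so small that every error $h\vartheta^{-C}$ below is at most $\vartheta$.

\emph{Step 2: freezing the inner part.} Let $a=\cO(1)$ be an amplitude and $y=\Gamma_x(\eps v)$. Then
\[
\frac{x-y}\eps=-v+O(\eps|v|^2),\qquad\frac{\zeta\cdot(y-x)}\eps=\zeta'\cdot v+O(R\eps|v|^2),\qquad a(y)=a(x)+|v|\,\cO(h).
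\]
By \eqref{inner}, the far part of $W^{\rm in}_\eta$ contributes $\cO(h\vartheta^{-C})$. Up to the same error, its near part multiplies $a$ by $\int_{T_x\Sigma}k_\eta(-v)e^{i\zeta\cdot v}dv$. The sum over $\eta$ of these factors is
\[
\mathsf w^{\rm in}_\xi:=\frac1{2\pi}\int_\R\mathsf K^{\rm in}(-\xi+tn)\,dt.
\]
By the resolvent identity and \eqref{coer}, replacing the true mass by the artificial one changes this by $\cO(h^2\vartheta^{-4})$. We make this replacement.

\emph{Step 3: the operator $\cP$.} The kernel of $\eps S_\eta^{-1}$ is $O(\eps|x-y|^{-d})$, so its far part contributes $\cO(h)$. By Lemma \ref{lemsym}, it suffices to show that $\eps e_{-\zeta}S_\eta^{-1}(e_\zeta a)$ is the product of $a$ by the principal symbol at $\zeta'$, up to $\cO(\vartheta)$.

In local coordinates, let $p(z,k)$ be the full symbol. Split $\eps p(z,w/\eps)$ by means of $\chi(|w|/\vartheta)$. The low frequency part has a kernel of $L^1$ norm $O(\vartheta)$. Write the other part as $p^{\rm in}(z,w)(1+|w|^2)$. The operator $1-\eps^2\Delta_z$ multiplies $e_\zeta a$ by the value of its symbol at the gradient of the phase $\zeta\cdot x$, up to $\cO(h)$. The kernel of $p^{\rm in}$ is integrable, with moments of order at most two bounded by $\vartheta^{-C}$, so it can be frozen as in Step 2. We thus obtain the value of $(1-\chi(|w|/\vartheta))\,\eps p(z,w/\eps)$ at the gradient of the phase. This differs from the principal symbol by $\cO(\vartheta)$, which proves the second assertion.

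\emph{Step 4: the outer parts.} We have
\[
\varrho_\zeta e_\zeta=\frac{h^2}{\varrho_\zeta}e_\zeta-i\eps\frac{\zeta'}{\varrho_\zeta}\cdot\nabla_\Sigma e_\zeta,\qquad\eps\Bigl|\nabla\frac{\zeta'}{\varrho_\zeta}\Bigr|\lesssim h.
\]
Let $B$ satisfy the first bound in \eqref{outer}, and let $a=\cO(1)$ be an amplitude. Since $\eps/\ell=\vartheta$, one integration by parts gives
\begin{equation}\label{key}
\int_\Sigma B(x,y)\,e_\zeta(y)\varrho_\zeta(y)\,a(y)\,dy=\cO(\vartheta).
\end{equation}
This applies to the near and far parts of $W^1_\eta$ and $W^2_\eta$.

Now put $\tilde a=\mathsf q_\xi a^\xi$. We estimate its contributions to $\mathsf pW\mathsf q\mathbf a$, using Lemma \ref{lemsym}.
\begin{itemize}
\item $W^3_\eta$ contributes $\cO(\eps/\ell)=\cO(\vartheta)$.
\item $\Pi_\eta\tilde a$ contains the factor $\varrho_\zeta$. So $W^2_\eta\Pi_\eta$ contributes $\cO(\vartheta)$, by \eqref{key}.
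\item The far part of $\Pi_\eta W^1_\eta$ is $\cO(1)$, and \eqref{action} assigns it to the index $\eta$. It is then multiplied by $\mathsf p_\eta\Pi_\eta=\cO(\varrho_0)=\cO(h)$.
\item The near part of $\Pi_\eta W^1_\eta$ is multiplied by $\mathsf p_\xi(x)\Pi_\eta$, which contains the factor $\varrho_\zeta(x)$. On the support of the kernel, $\varrho_\zeta(x)=\varrho_\zeta(y)+\cO(h)$. So \eqref{key} gives $\cO(\vartheta)$.
\end{itemize}
Together with Step 2, this shows that $\mathsf p(W-\mathsf w^{\rm in})\mathsf q\mathbf a=\cO(\vartheta)$.

It remains to compare $\mathsf w^{\rm in}$ with $\mathsf w$. The difference $\mathsf w_\xi-\mathsf w^{\rm in}_\xi$ is a sum over those $\eta$ for which $|\zeta'|\leq2\vartheta$, so that $\varrho_\zeta\leq3\vartheta$. By \eqref{Kdec}, each term has the form $\Pi_\eta\cO(1)+\cO(1)\Pi_\eta+\cO(\vartheta)$. Hence $\mathsf p_\xi(\mathsf w_\xi-\mathsf w^{\rm in}_\xi)\mathsf q_\xi=\cO(\vartheta)$.
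\end{proof}

\subsection{The iteration}

\begin{theo}\label{theopar}
Let $\Omega$ be any smooth bounded domain. For every $M$ there is a state $\boldsymbol\sigma$, whose complexity depends only on $M$ and $d$, such that \eqref{ansatz} with $\sigma=\langle\boldsymbol\sigma\rangle$ gives the solution of \eqref{trunc} up to an error $\lesssim\eps^M$ in $H^1(\R^d)$.
\end{theo}

\begin{proof}
Let $\mathbf g_0$ be the state whose only nonzero entry is $(g_\xi)_\xi-U_F|_\Sigma$, with index $0$. Define
\[
\boldsymbol\sigma_j:=\cP(\mathbf g_j-W\mathsf q\mathbf g_j),\qquad\mathbf g_{j+1}:=W(\mathsf q\mathbf g_j-\boldsymbol\sigma_j).
\]
Since $S^0\cP=I$, we have $S\langle\boldsymbol\sigma_j\rangle=\langle\mathbf g_j\rangle-\langle\mathbf g_{j+1}\rangle$. If $\mathbf g_j=\cO(h^s)$, then Lemma \ref{lemgain} and \eqref{ident} give
\[
\boldsymbol\sigma_j=\mathsf p(I-\mathsf w\mathsf q)\mathbf g_j+\cO(h^{s+\gamma})=\mathsf q\mathbf g_j+\cO(h^{s+\gamma}),
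\]
so that $\mathbf g_{j+1}=\cO(h^{s+\gamma})$. Hence $\mathbf g_j=\cO(h^{j\gamma})$.

Take $\boldsymbol\sigma=\sum_{i<j}\boldsymbol\sigma_i$. Then \eqref{ansatz} solves the system exactly off $\Sigma$. The error in the boundary condition of \eqref{trunc} is $\cO(h^{j\gamma-2})$ in $C^1(\Sigma)$. For large $j$, coercivity gives the result.
\end{proof}

Let $E\subset\Omega$ be compact. For $x\in E$ and $y\in\Sigma$, the function $\beta$ in the kernel of $\cG_\xi$ vanishes to infinite order at $t=0$. Moreover $\kappa(D)e_\xi\Pi_\xi\cG e_{-\xi}$ has a kernel which is smooth in $(x,y,\eps)$, as in the proof of Lemma \ref{lemstd}. Theorem \ref{theopar} therefore gives
\begin{equation}\label{obs}
u[R,A,g]=\sum_{|\zeta|\leq2R}e_\zeta I_\zeta\quad\text{on }E,\qquad\kappa(D)u[R,A,g]=I\quad\text{on }\overline\Omega,
\end{equation}
up to errors $\lesssim\eps^M$, in $L^2(E)$ and in every $C^j(\overline\Omega)$ respectively. Here $I_\zeta$ and $I$ are moderate sums of integrals \eqref{tame} of bounded complexity, in which $x_0=x$ is merely a smooth parameter: it does not occur in the $X_i$.

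\section{Asymptotics of tame integrals}\label{secasy}

\begin{prop}\label{propasy}
Assume {\bf(ALG)} or {\bf(DIV)}. Let $I(x,h)$ be an integral \eqref{tame} in which $x_0=x$ is merely a smooth parameter. For every $M$,
\[
I(x,h)=\sum_{(r,l)\in\mathcal E}\ \sum_{\nu\in\mathcal N}\eps^r|\log\eps|^le^{i\nu/\eps}I_{r,l,\nu}(x)+\eps^MI_M(x,h),
\]
where the $C^j$ norms in $x$ of $I_{r,l,\nu}$ and $I_M$ are moderate. The finite set $\mathcal E\subset\Q\times\mathbb N$ depends only on $\Omega$, $M$ and the complexity. The set $\mathcal N\subset\R$ has moderate cardinality and does not depend on $G$.
\end{prop}

\subsection{Three lemmas}

The assumptions on $\Omega$ are used only through the first lemma. In it, $\langle\xi\rangle:=1+|\xi|$.

\begin{lem}\label{lemchart}
Assume {\bf(ALG)} or {\bf(DIV)}. There are a Diophantine tuple $\alpha$ and constants $\tau,\tau_j$ with the following property. Let $\xi\in\Z^d\setminus\{0\}$ and $|\xi'(x_*)|\leq\langle\xi\rangle^{-\tau}$. Then there are a chart $z$ on $\Sigma\cap B(x_*,\langle\xi\rangle^{-\tau})$, a constant $c$, and an integer polynomial $P$ of degree at most $\tau$ with coefficients at most $\langle\xi\rangle^\tau$, such that $\varphi:=\xi\cdot x-c$ satisfies
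\[
P(\alpha,z,\varphi)=0,\qquad|\partial_\varphi P(\alpha,z,\varphi)|\geq\langle\xi\rangle^{-\tau}.
\]
The $C^j$ norms of $z$, $z^{-1}$ and $\varphi$ are at most $\langle\xi\rangle^{\tau_j}$.
\end{lem}

\begin{proof}
Under {\bf(ALG)}, let $\alpha$ be the tuple of coefficients of $P_\Omega$. The vector $\xi$ is almost parallel to $\nabla P_\Omega(x_*)$. Suppose that its largest coordinate is $\xi_d$. Take $z=(x_1,\dots,x_{d-1})$, $c=0$ and
\[
P=\xi_d^{\deg P_\Omega}\,P_\Omega\Bigl(z,\ \bigl(\varphi-\textstyle\sum_{i<d}\xi_iz_i\bigr)/\xi_d\Bigr).
\]

Under {\bf(DIV)}, if $\tau$ is large, the inverse of the Hessian of $\xi\cdot x$ at $x_*$ is bounded by a power of $\langle\xi\rangle$ independent of $\tau$. The inverse function theorem gives a critical point very close to $x_*$. The Morse lemma gives a chart around it in which $\xi\cdot x=c+\sum\pm z_i^2$. The usual proofs of both results bound the inverse size of the chart, and its derivatives, by powers of $\langle\xi\rangle$. Take $P=\varphi-\sum\pm z_i^2$.
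\end{proof}

\begin{lem}\label{lemarith}
Let $\alpha$ be Diophantine. A real valued function $\psi$ on a subset of $\R^s$, semialgebraic over $\Q(\alpha)$, satisfies $|\psi(p)|\leq C(1+|p|)^C$ at the integer points of its domain.
\end{lem}

\begin{proof}
The graph of $\psi$ is described by the signs of finitely many integer polynomials $P_i(\alpha,p,u)$. Its fibre over $p$ is a single point, so $\psi(p)$ is a root of some $P_i(\alpha,p,\cdot)$ which is not identically zero. For integer $p$, the leading coefficient of this polynomial is a nonzero value at $\alpha$ of an integer polynomial of bounded degree, with coefficients at most $C(1+|p|)^C$. It is thus bounded below by a negative power of $2+|p|$. Cauchy's bound for the roots concludes.
\end{proof}

By the Tarski--Seidenberg theorem \cite{BCR}, this applies to every function defined by a first order formula over $\Q(\alpha)$.

\begin{lem}\label{lempush}
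Let $G\in C^K([0,1]^m)$. The image of the measure $G(w)\prod dw_j/w_j$ under the map $w\mapsto u=\prod w_j$ is $\sum_{l<m}G_l(u)(\log u)^l\,du/u$. Here $\|G_l\|_{C^{K'}}\leq C\|G\|_{C^K}$, and $K'\to\infty$ as $K\to\infty$.
\end{lem}

\begin{proof}
By induction on $m$, it suffices to show that $\int_u^1(\log t)^lG(t,u/t)\,dt/t$ is a polynomial of degree at most $l+1$ in $\log u$, with $C^{K'}$ coefficients, when $G$ may depend on further variables. Let $J=\lfloor K/4\rfloor$. Taylor's formula writes $G(t,s)$ as a sum of terms of four kinds, with $i,j<J$:
\[
c_{ij}\,t^is^j,\qquad t^Js^jG_j(t),\qquad t^is^J\tilde G_i(s),\qquad(ts)^J\tilde G(t,s).
\]
The first kind is integrated explicitly. For the second, write $\int_u^1=\int_0^1-\int_0^u$ and substitute $t=ut'$ in the last integral. The third is symmetric to the second. The fourth gives $u^J$ times a function whose $i$-th derivative is $O(u^{-i}(1+|\log u|)^{l+1})$, hence a function of class $C^{J-1}$.
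\end{proof}

\subsection{Proof of Proposition \ref{propasy}}

The construction is linear in $G$ and commutes with derivatives in $x$, so we omit $x$. We also omit the factor $h^{-b}$.

\emph{Step 1: algebraic charts.} Put $\delta_1=(1+2R)^{-\tau}$, where $\tau$ is large. Let $\delta\ll\delta_1/R$ have a moderate inverse. By a partition of unity, each $x_j$ may be assumed to range over a ball of radius $\delta$. Group into one cluster the indices whose balls are joined by a chain of these balls, at consecutive distances at most $\delta$. Each cluster lies within $3J\delta$ of a point $x_*$, and different clusters are at least $\delta$ apart.

At most one pair $\pm\xi$ of primitive vectors of length at most $2R$ satisfies $|\xi'(x_*)|\leq\delta_1$. Call resonant, for this cluster, the multiples of $\xi$; if there is no such $\xi$, only $0$ is resonant. Every other $\zeta$ satisfies $|\zeta'|\geq\delta_1/2$ on the cluster. If some $\zeta_j$ is not resonant for its cluster, each integration by parts in $x_j$ gains a factor $h$ by \eqref{hsmooth}, and the integral is negligible.

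We may therefore assume $\zeta_j=k_j\xi$ with $k_j\in\Z$. We use on the cluster the chart of Lemma \ref{lemchart}. If there is no $\xi$, we use graph coordinates, with $P=\varphi=0$ as the equation. By (C2), the $X_i$ can be replaced as follows:
\begin{itemize}
\item $(\zeta'(x_j),h)$, with $\zeta\neq0$ resonant, by $(\nabla_zP(\alpha,z_j,\varphi_j),h)$, since $\nabla_z\varphi=-\nabla_zP/\partial_\varphi P$;
\item $(x_j-x_{j'},h)$, with $j,j'$ in the same cluster, by $(z_j-z_{j'},h)$;
\item the remaining ones by $h$ if $\zeta=0$, and by $1$ otherwise.
\end{itemize}

Let $p$ be the integer vector formed by the $k_j$ and the coefficients of the polynomials $P=P_j$. Its length is moderate. Let $\mathcal X_p$ be the variety in the variables $(z_j,\varphi_j,\varphi_j^*,t)$ defined by
\[
P_j(\alpha,z_j,\varphi_j)=0,\qquad\varphi_j^*\,\partial_\varphi P_j(\alpha,z_j,\varphi_j)=1.
\]
These varieties form a smooth family $\mathcal X$ over the parameter space, defined over $\mathbf k:=\Q(\alpha)$, and $(z,t)$ are \'etale coordinates on the fibres. Up to a factor $e^{i\nu_0/\eps}$, the integral becomes
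\[
\int_{\mathcal X_p(\R)}1_{[0,1]^{J'}}(t)\,G\,e^{i\Phi/\eps}\,|dz\,dt|,\qquad\Phi:=\sum_jk_j\varphi_j.
\]
The integrand is supported in the compact set $\mathcal X_{p,H}$ of real points of norm at most $H$, for some moderate integer $H$.

Let $f_1,f_2,\dots$ be the functions $t_i$, $1-t_i$, and the components of the $\nabla_zP_j$ and of the $z_j-z_{j'}$. Each variable $[\ell_iX_i]$ is the direction of a vector whose entries are monomials in $h$ and these functions. For a given complexity, only finitely many such configurations occur.

\emph{Step 2: resolution in families.} We use Hironaka's theorem \cite{Hi,Ko} in the following form. Let $X$ be a smooth variety over a field of characteristic zero, $\mathcal D$ a simple normal crossing divisor, and $f$ a regular function which vanishes identically on no component. Then there is a projective morphism from a smooth variety to $X$, which is an isomorphism over $\{f\neq0\}$, and under which the preimage of $\mathcal D\cup\{f=0\}$ is a simple normal crossing divisor. Below, a function which vanishes identically on a component is omitted on that component.

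Let $\mathcal U$ be an irreducible subvariety of the parameter space. Over the field $\mathbf k(\mathcal U)$, apply the theorem to the generic fibre and to $\prod f_i$. The restrictions of $\Phi$ to the strata of the resulting divisor, the open stratum included, have finitely many critical values. Let $\Theta$ be the monic polynomial which has these values as simple roots. Apply the theorem again, to $\Theta(\Phi)$.

We obtain a morphism $\pi$ from a smooth variety $\mathcal Y$. This variety is covered by finitely many affine open sets with \'etale coordinates $y_1,\dots,y_m$, in which the divisor is $\{y_1\cdots y_{m_0}=0\}$, and:
\begin{enumerate}
\item[(a)] each $f_i$, the function $\Theta(\Phi)$ and the Jacobian of $\pi$ are either zero, or a unit times a monomial in $y_1,\dots,y_{m_0}$;
\item[(b)] $Z\Phi=\Theta(\Phi)$ for some regular combination $Z$ of the vector fields $y_j\partial_j$, $j\leq m_0$, and $\partial_j$, $j>m_0$.
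\end{enumerate}
Property (b) says that $\Theta(\Phi)$ belongs to an ideal, so it can be checked at each geometric point. Where $\Theta(\Phi)\neq0$, the second resolution has changed nothing and $\Phi$ is a submersion on the stratum. The ideal is then the unit ideal. Where $\Phi$ equals a root $c$, either $\Phi-c$ vanishes identically, or it is a unit times $y^\beta$ with some $\beta_j>0$ and $y_j=0$ at the point. In the latter case $y_j\partial_j\Phi$ is a unit times $\Phi-c$. This proves (b).

All these objects and properties spread out over a dense open subset of $\mathcal U$. By Noetherian induction, the parameter space is a finite union of locally closed $\mathbf k$-subvarieties over each of which they hold, fibre by fibre. In particular \emph{only finitely many monomials occur in {\rm(a)}, independently of $p$}.

\emph{Step 3: moderate bounds.} Embed the real points of $\mathcal Y$ in a Euclidean space by a $\mathbf k$-regular map. The set $\pi^{-1}(\mathcal X_{p,H})$ is compact. Hence, for fixed $K$, there is $\delta_K>0$ with the following properties.
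\begin{itemize}
\item Within distance $\delta_K$ of each of its points, the fibre lies in one open set of the cover, and $y$ is injective there.
\item On that neighbourhood, the embedding, $y$, $\pi$, the units, their inverses and the coefficients of $Z$ have $y$-derivatives of order at most $K$ bounded by $1/\delta_K$.
\item The complex roots of $\Theta$ are bounded by $1/\delta_K$ and are $\delta_K$ apart.
\end{itemize}
The supremum of such $\delta_K\leq1$ is a semialgebraic function of $(p,H)$ over $\mathbf k$. By Lemma \ref{lemarith}, we can choose $\delta_K$ with a moderate inverse.

A partition of unity with moderately many terms therefore reduces the integral to integrals over $y\in\R^m$, with moderate $C^K$ bounds. After a further partition according to the values of $\Phi$, we are in one of two cases. Either $1/\Theta(\Phi)$ is moderate, or $\Phi$ is close to a single real root $c$ of $\Theta$. In the second case $\Phi-c$ is zero or a unit times a monomial.

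\emph{Step 4: the oscillations.} We work on one orthant of the variables $y_1,\dots,y_{m_0}$. There, by (a), the indicator function and the absolute value of the Jacobian are smooth. The field $Z$ is tangent to the faces of the orthant, so integration by parts produces no boundary term. Since $Zf_i$ is a smooth multiple of $f_i$, (C1) shows that $Z$ preserves the form of the amplitude.

In the first case of Step 3, each integration by parts gains a factor $\eps$, and the integral is negligible. In the second case, put
\[
s:=\frac{\Phi-c}\eps,\qquad Z':=\frac{\Phi-c}{\Theta(\Phi)}Z,\qquad\text{so that}\quad Z's=s,\quad e^{is}=\frac{(1+Z')e^{is}}{1+is}.
\]
If $\Phi\equiv c$, nothing needs to be done. Otherwise we integrate by parts $K_1$ times, with $K_1$ large and $K$ much larger. The integral becomes $e^{ic/\eps}$ times the integral of $e^{is}(1+is)^{-K_1}$ against an amplitude of the same form, with the extra variable $[s]$.

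\emph{Step 5: monomial substitutions.} Split into orthants in all the variables, and dilate $y$ by a moderate factor, so that $(y,h)\in(0,1]^{m+1}$. Consider the finitely many monomials in $(y,h)$ which occur in the variables $[\ell_iX_i]$ and $[s]$. In logarithmic coordinates, subdivide the orthant into rational simplicial cones on each of which these monomials are totally ordered. Each cone is the image of $v\in(0,1]^{m+1}$ under a monomial map, and of any two of our monomials one divides the other as a monomial in $v$.

Dividing a vector by its dominant monomial, we see that all the variables $[\,\cdot\,]$ are smooth on $[0,1]^{m+1}$. The quantity $s$ is a unit times a monomial in $v$ or its inverse. So $e^{is}(1+is)^{-K_1}$ is of class $C^{K_2}$ whenever $2K_2<K_1$.

Consequently the product of our integral by $dh/h$ is a finite sum of images of measures $\tilde G(v)\,v^{\beta'}\prod dv_j/v_j$ under monomial maps $h=v^\beta$. Here $\tilde G$ has a moderate $C^{K_2}$ norm, $\beta$ and $\beta'$ have nonnegative integer entries, and $\beta'_j\geq1$ when $\beta_j=0$. Integrate out the variables with $\beta_j=0$. For the others put $v_j=w_j^{Q/\beta_j}$, where $Q$ is a common multiple of these $\beta_j$. Then $h^{1/Q}=\prod w_j$.

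Lemma \ref{lempush} shows that the integral is a polynomial in $\log h$, whose coefficients are functions of $h^{1/Q}$ with as many moderate derivatives as we wish. The integer $Q$ and the degree of the polynomial are independent of $p$, $R$ and $K$. Taylor's formula gives the expansion. The frequencies are the numbers $\nu_0+c$, which do not depend on $G$. \qed

\section{Proof of the expansions}\label{secproof}

We assume {\bf(ALG)} or {\bf(DIV)}. Until section \ref{secback}, the remainder in \eqref{exp} is measured in $L^2(E)$, where $E$ is the closure of a smooth subdomain.

\subsection{Uniqueness of the coefficients}\label{secuniq}

Testing \eqref{exp} against $\varphi e_{-\xi}$, with $\varphi$ smooth and compactly supported, reduces the question to scalar expansions. Suppose that $(r,l)$ is the dominant pair of a scalar expansion. Then
\[
v_{r,l,\nu}=\lim_{T\to\infty}\frac1T\int_T^{2T}e^{-i\nu\tau}\,\tau^r(\log\tau)^{-l}\,v^{1/\tau}\,d\tau.
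\]
The next coefficients are obtained by subtracting this term and repeating. We draw three consequences.
\begin{itemize}
\item The coefficients are unique.
\item If $v^\eps=O(\eps^{r_0})$, all the terms larger than $\eps^{r_0}$ vanish. If $v^\eps=o(\eps^{r_0})$, all the terms with $r\leq r_0$ vanish.
\item If $v^\eps$ depends measurably on a parameter, so do its coefficients. An expansion with uniform bounds, fixed exponents and a fixed countable set of frequencies can thus be integrated in the parameter.
\end{itemize}

\subsection{Removing the truncation}

\begin{prop}\label{propaux}
Let $A$ satisfy {\bf(A1)}--{\bf(A3)}. The family $\mathcal T_\eps(F,g)$ has a complete expansion in $L^2(E)$. The family $\kappa(D)\mathcal T_\eps(F,g)$ has one in every $C^j(\overline\Omega)$, with coefficients independent of $y$. The sets of exponents and frequencies do not depend on $F,g,\lambda$. The bounds are uniform for $\lambda\in\mathcal C$ and for $(F,g)$ in a bounded set.
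\end{prop}

\begin{proof}
By \eqref{obs} and Proposition \ref{propasy}, the statement holds for $u[R,A',g']$, for every admissible $A'$, with moderate bounds. For a given $M$ the exponents do not depend on $R$, and the frequencies do not depend on $A'$ or $g'$.

Choose $C_2$ so large that $|A-C_2I|\leq C_2-c_0/2$. Every complex tensor with $|A'-C_2I|\leq C_2-c_0/4$ is admissible for $c_1=c_0/4$ and $C_1=2C_2$. Let $R$ be a large power of $2$, and let $A_R,g_R$ be the Fourier sums of $A,g$ over $|\xi|\leq\sqrt R$. Put $u^R:=u[R,A_R,g_R]$. We claim that in the expansion of $u^{2R}-u^R$ to order $M$, the coefficients and the remainder are $O(R^{-K})$ for every $K$.

If $\Delta$ is holomorphic near the disc $|\varsigma|\leq\rho$, with $\rho>1$, and vanishes to order $J$ at $0$, then
\begin{equation}\label{cauchy}
\Delta(1)=\frac1{2\pi i}\oint_{|\varsigma|=\rho}\frac{\Delta(\varsigma)}{\varsigma^J(\varsigma-1)}\,d\varsigma.
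\end{equation}
We apply this twice.

First let $A_\varsigma:=C_2I+\varsigma(A_R-C_2I)$. It is admissible on a disc of fixed radius $\rho>1$. Take
\[
\Delta(\varsigma):=u[2R,A_\varsigma,g_R]-u[R,A_\varsigma,g_R].
\]
The $j$-th Taylor coefficient of the solution of \eqref{trunc} is obtained from the previous one by multiplying its gradient by $A_R-C_2I$, and inverting an operator which does not couple the modes. It therefore involves only modes $|\xi|\leq(j+1)\sqrt R$. For $j<J:=\lfloor\sqrt R\rfloor$ it is unaffected by the truncation, so $\Delta$ vanishes to order $J$. Integrating the expansions in \eqref{cauchy}, we obtain for $\Delta(1)$ moderate bounds multiplied by $\rho^{-J}$.

Secondly take
\[
\Delta(\varsigma):=u\bigl[2R,\,A_R+\varsigma(A_{2R}-A_R),\,g_R+\varsigma(g_{2R}-g_R)\bigr]-u[2R,A_R,g_R].
\]
Since $A$ and $g$ are smooth, for any $K$ and for large $R$ the tensors are admissible and the data stay in a bounded set when $|\varsigma|\leq R^K$. Formula \eqref{cauchy} with $J=1$ gains a factor $R^{-K}$. The sum of the two functions $\Delta(1)$ is $u^{2R}-u^R$, which proves the claim.

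The first comparison also applies with the solution of \eqref{aux} in place of $u[2R,\cdot,\cdot]$, because its Taylor coefficients obey the same recursion. With the energy estimate, this shows that $u^R\to\mathcal T_\eps(F,g)$ in $H^1$ for fixed $\eps$. We conclude by summing the expansions of $u^{2R}-u^R$ over dyadic $R$. The same argument applies to $\kappa(D)u^R$.
\end{proof}

\subsection{Back to the Dirichlet problem}\label{secback}

Let $\mathcal C$ be disjoint from the Dirichlet spectrum of $L_0$. By classical homogenization, $L_\eps^{-1}\to L_0^{-1}$ in norm on $L^2(\Omega)$. Hence the Dirichlet resolvent $(L_\eps-\lambda)^{-1}$ is uniformly bounded for $\lambda\in\mathcal C$ and small $\eps$.

For $f\in C^\infty(\overline\Omega)$, let $\tilde v\in C_c^\infty(\R^d)$ be the image of $(L_0-\lambda)^{-1}f$ under a continuous linear extension operator. Put
\[
\mathcal R_\eps f:=\mathcal T_\eps\bigl((L_0+\mu(D))\tilde v,\,0\bigr),\qquad\mathcal Q_\eps f:=\kappa(D)(\mathcal R_\eps f-\tilde v)\big|_{\overline\Omega}.
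\]
Then $\mathcal R_\eps f$ vanishes on $\Sigma$, and $(L_\eps-\lambda)\mathcal R_\eps f=f-\mathcal Q_\eps f$ in $\Omega$. Therefore
\begin{equation}\label{neumann}
(L_\eps-\lambda)^{-1}f=\sum_{j<J}\mathcal R_\eps\mathcal Q_\eps^jf+(L_\eps-\lambda)^{-1}\mathcal Q_\eps^Jf.
\end{equation}

Proposition \ref{propaux} expands $\mathcal R_\eps f$ and $\mathcal Q_\eps f$. The coefficients and remainders are linear in $f$ and bounded on bounded sets. So each of their norms is controlled by a single $C^{j'}$ norm of $f$. It follows that both operators can be applied term by term to a complete expansion in $C^\infty(\overline\Omega)$ whose coefficients do not depend on $y$.

The function $\tilde v$ is the unique solution of the homogenized form of \eqref{aux} with the same data. By classical homogenization, $\mathcal R_\eps f\rightharpoonup\tilde v$ in $H^1(\R^d)$, so $\mathcal Q_\eps f\to0$. By section \ref{secuniq}, the expansion of $\mathcal Q_\eps f$ has only positive exponents. Those below $1$ belong to a fixed finite set, so $\|\mathcal Q_\eps f\|_{C^j}\leq C\eps^{r_0}\|f\|_{C^{j'}}$ for some fixed $r_0>0$. Taking $J$ large in \eqref{neumann}, we conclude that
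\begin{equation}\label{resolv}
(L_\eps-\lambda)^{-1}f\ \text{ has a complete expansion in }L^2(E),\text{ uniformly in }\lambda\in\mathcal C.
\end{equation}
The same holds when $f$ is replaced by a family with a complete expansion in $C^\infty(\overline\Omega)$, whose coefficients do not depend on $y$.

\begin{proof}[Proof of Theorem \ref{theosol}]
With $\lambda=0$, the solution of \eqref{sys} is
\[
u^\eps=\mathcal T_\eps(0,g)+L_\eps^{-1}\bigl(f+\kappa(D)\mathcal T_\eps(0,g)\bigr).
\]
So it has a complete expansion in $L^2(E)$. It is bounded in $L^2(\Omega)$ by the uniform estimates of Avellaneda and Lin \cite[Theorem 3]{AL}, hence all exponents are nonnegative. By interior Schauder estimates, the $C^1(E)$ norm of the remainder is $O(\eps^{-C})$, with $C$ independent of $M$. Since $M$ is arbitrary, interpolation makes the expansion uniform on $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoeig}]
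Let $\mathcal C$ be a small circle around $\lambda^0$. For small $\eps$ it encloses exactly $q$ eigenvalues $\lambda^\eps_j$, with real orthonormal eigenfunctions $\psi^\eps_j$. Choose real $\varphi_1,\dots,\varphi_q\in C_c^\infty(\Omega)$ whose projections form a basis of the eigenspace of $\lambda^0$. For $k=0,1$ put
\[
N_k^\eps:=\Bigl(\frac1{2\pi i}\oint_{\mathcal C}\lambda^k\bigl\langle(\lambda-L_\eps)^{-1}\varphi_a,\varphi_b\bigr\rangle\,d\lambda\Bigr)_{a,b}.
\]
By \eqref{resolv} and section \ref{secuniq}, these matrices have complete expansions. The matrix $N_0^\eps$ tends to a positive definite limit, so its expansion consists of this limit and of terms with positive exponents. Complete expansions can be multiplied, and Taylor's formula gives one for $(N_0^\eps)^{-1/2}$. Thus
\[
H^\eps:=(N_0^\eps)^{-1/2}N_1^\eps(N_0^\eps)^{-1/2}
\]
has a complete expansion.

With $B:=(\langle\varphi_a,\psi^\eps_j\rangle)_{a,j}$, we have $N_0^\eps=BB^T$ and $N_1^\eps=B\diag(\lambda^\eps_j)B^T$. The matrix $(N_0^\eps)^{-1/2}B$ is orthogonal, so the eigenvalues of $H^\eps$ are the $\lambda^\eps_j$. The estimate $\lambda_j^\eps-\lambda^0=O(\eps)$ of \cite{KLS} shows that the exponents of $H^\eps-\lambda^0I$ are at least $1$.

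If $q=1$, then $\psi_1^\eps=\pm(N_0^\eps)^{-1/2}\frac1{2\pi i}\oint_{\mathcal C}(\lambda-L_\eps)^{-1}\varphi_1\,d\lambda$. This has a complete expansion in $L^2(E)$, which is uniform on $E$ by interpolation as above.
\end{proof}

\section{Generic and exceptional orientations}\label{secari}

\begin{proof}[Proof of Proposition \ref{propae}]
Let $\mathcal Z_\delta$ be the set of unit vectors $\omega$ such that $|\omega'(x)|+|\det dn(x)|\leq\delta$ for some $x\in\Sigma$. Cover $\Sigma$ by $O(\delta^{-(d-1)/2})$ balls of radius $\delta^{1/2}$. If a ball contains a point where $|\det dn|\leq\delta$, then $dn$ has a singular value at most $\delta^{1/(d-1)}$ at that point. The image of the ball under $n$, thickened by $C\delta$, lies in a box with $d-2$ sides $O(\delta^{1/2})$ and one side $O(\delta^{1/2+1/d})$. Hence $\mathcal Z_\delta$ has measure $O(\delta^{1/d})$.

Take $\tau>d^2$. By the Borel--Cantelli lemma, for almost every rotation, only finitely many rotated directions $\xi/|\xi|$ lie in $\mathcal Z_{|\xi|^{-\tau}}$, and none lies in $\bigcap_\delta\mathcal Z_\delta$. This gives {\bf(DIV)}.
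\end{proof}

\begin{proof}[Proof of Theorem \ref{theoliou}]
If $\theta$ is rational, {\bf(ALG)} holds. Let $\theta$ be irrational. The curvature of $\partial\Omega_\theta$ vanishes, to second order, at four points only. Their normals are parallel to $(1,\theta)$ or $(-\theta,1)$. So if $|\xi'(x)|+|\det dn(x)|\leq\delta$, the vector $\xi$ makes an angle $O(\delta^{1/2})$ with one of these lines. If $\theta$ is not a Liouville number, {\bf(DIV)} follows.

Now let $\theta$ be a Liouville number. Take $L_\eps=-\Delta$, $f=0$, and $g=g(y)$ smooth with mean zero. Then
\[
u^\eps(0)=\sum_{\xi\neq0}\hat g(\xi)\,I(\xi/\eps),\qquad I(k):=\int_\Sigma e^{ik\cdot x}P(x)\,dx,
\]
where the Poisson kernel $P$ with pole $0$ is smooth, positive and even. Van der Corput's lemma gives $|I(k)|\leq C|k|^{-1/4}$. For each fixed $\xi$ the critical points are non degenerate, so $I(\xi/\eps)=O(\eps^{1/2})$. By dominated convergence, $u^\eps(0)=o(\eps^{1/4})$.

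Suppose that $u^\eps$ has a complete expansion for every such $g$. By section \ref{secuniq}, $u^\eps(0)=O(\eps^{1/4+\delta})$ for some $\delta=\delta(g)>0$. Baire's theorem, in the Fr\'echet space of these $g$, provides $\delta>0$, $K$ and $C$ such that
\begin{equation}\label{baire}
|I(\xi/\eps)|\leq C|\xi|^K\eps^{1/4+\delta}\qquad\text{for all }\xi\in\Z^2\setminus\{0\},\ 0<\eps\leq1.
\end{equation}
Let $\omega:=(1,\theta)/\sqrt{1+\theta^2}$. Stationary phase at the two flat points with normals $\pm\omega$ gives
\[
I(\tau\omega)=c\,\tau^{-1/4}\cos(b\tau-\pi/8)+o(\tau^{-1/4}),\qquad b,c>0.
\]
Fix $L>(K+1)/\delta$, with $L\geq2$. There are arbitrarily large $\xi\in\Z^2$ with $\bigl|\xi/|\xi|-\omega\bigr|\leq|\xi|^{-2L}$. Choose $\tau=|\xi|^L+O(1)$ so that the cosine equals $1$, and put $\eps=|\xi|/\tau$. Then $I(\xi/\eps)-I(\tau\omega)=O(\tau^{-1})$. So \eqref{baire} yields $\tau^{-1/4}\leq C|\xi|^{K+1}\tau^{-1/4-\delta}$, where we have assumed, as we may, that $\delta\leq3/4$. This is false for large $\xi$.
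\end{proof}

\begin{thebibliography}{AKMP}

\bibitem[AA]{AA} G. Allaire and M. Amar. Boundary layer tails in periodic homogenization. \emph{ESAIM Control Optim. Calc. Var.} 4 (1999).

\bibitem[AGV]{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko. \emph{Singularities of differentiable maps, II}. Birkh\"auser, 1988.

\bibitem[AKMP]{AKMP} S. Armstrong, T. Kuusi, J.-C. Mourrat and C. Prange. Quantitative analysis of boundary layers in periodic homogenization. \emph{Arch. Ration. Mech. Anal.} 226 (2017).

\bibitem[AL]{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem[ASS]{ASS} H. Aleksanyan, H. Shahgholian and P. Sj\"olin. Applications of Fourier analysis in homogenization of Dirichlet problem, I and II. arXiv:1205.5210 and arXiv:1209.0483.

\bibitem[AV]{AV} S. Armstrong and R. Venkatraman. Asymptotic expansion of the spectrum for periodic Schr\"odinger operators. arXiv:2209.12220.

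\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy. \emph{Real algebraic geometry}. Springer, 1998.

\bibitem[BLP]{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou. \emph{Asymptotic analysis for periodic structures}. North-Holland, 1978.

\bibitem[BS]{BS} J. Br\"uning and R. Seeley. Regular singular asymptotics. \emph{Adv. Math.} 58 (1985).

\bibitem[FZ]{FZ} W. M. Feldman and Y. P. Zhang. Continuity properties for divergence form boundary data homogenization problems. \emph{Anal. PDE} 12 (2019).

\bibitem[GM1]{GM1} D. G\'erard-Varet and N. Masmoudi. Homogenization in polygonal domains. \emph{J. Eur. Math. Soc.} 13 (2011).

\bibitem[GM2]{GM2} D. G\'erard-Varet and N. Masmoudi. Homogenization and boundary layers. \emph{Acta Math.} 209 (2012).

\bibitem[Hi]{Hi} H. Hironaka. Resolution of singularities of an algebraic variety over a field of characteristic zero. \emph{Ann. of Math.} 79 (1964).

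\bibitem[H\"o]{Ho} L. H\"ormander. \emph{The analysis of linear partial differential operators, III}. Springer, 1985.

\bibitem[KLS]{KLS} C. E. Kenig, F. Lin and Z. Shen. Estimates of eigenvalues and eigenfunctions in periodic homogenization. \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem[Ko]{Ko} J. Koll\'ar. \emph{Lectures on resolution of singularities}. Princeton University Press, 2007.

\bibitem[Mo]{Mo} S. Moskow. A cell problem for the boundary density and approximation of boundary correctors in homogenization theory. arXiv:2610.17026.

\bibitem[MV]{MV} S. Moskow and M. Vogelius. First-order corrections to the homogenised eigenvalues of a periodic composite medium. A convergence proof. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997).

\bibitem[P1]{P1} C. Prange. Asymptotic analysis of boundary layer correctors in periodic homogenization. \emph{SIAM J. Math. Anal.} 45 (2013).

\bibitem[P2]{P2} C. Prange. First-order expansion for the Dirichlet eigenvalues of an elliptic system with oscillating coefficients. arXiv:1111.2517.

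\bibitem[PS]{PS} L. Parnovski and R. Shterenberg. Complete asymptotic expansion of the integrated density of states of multidimensional almost-periodic Schr\"odinger operators. \emph{Ann. of Math.} 176 (2012).

\bibitem[SV]{SV} F. Santosa and M. Vogelius. First-order corrections to the homogenized eigenvalues of a periodic composite medium. \emph{SIAM J. Appl. Math.} 53 (1993).

\bibitem[SZ1]{SZ1} Z. Shen and J. Zhuge. Boundary layers in periodic homogenization of Neumann problems. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem[SZ2]{SZ2} Z. Shen and J. Zhuge. Regularity of homogenized boundary data in periodic homogenization of elliptic systems. \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem[Z1]{Z1} J. Zhuge. Homogenization and boundary layers in domains of finite type. \emph{Comm. Partial Differential Equations} 43 (2018).

\bibitem[Z2]{Z2} J. Zhuge. First-order expansions for eigenvalues and eigenfunctions in periodic homogenization. arXiv:1804.10739.

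\end{thebibliography}

\end{document}
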